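\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cF}{c_{\mathrm{Fano}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}

\keywords{Fano varieties, rationally connected varieties, symmetric groups, essential dimension}
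\subjclass[2020]{Primary: 14J45, 14J50; Secondary: 14E07, 14M22}

\begin{document}

\title{The largest symmetric group acting on a Fano variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $n$, we determine the largest symmetric group that acts faithfully on an $n$-dimensional Fano variety. Its degree is $n+\lceil(1+\sqrt{8n+9})/2\rceil$, as Esser, Ji, and Moraga expected. The same sharp bound holds for alternating groups, and for birational actions on rationally connected varieties.

As consequences, we obtain the sharp bound for klt singularities of large dimension, and we show that the essential dimension of $S_k$ exceeds $k-\sqrt{2k}-1/2$ for large $k$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns symmetric groups acting on Fano varieties, which we allow to have klt singularities. By the work of Prokhorov--Shramov \cite{PS16} and Birkar \cite{Bir21}, there is a largest integer $m(n)$ such that $S_{m(n)}$ acts faithfully on some Fano variety of dimension $n$. Esser, Ji, and Moraga \cite[Theorem 1]{EJM} proved that $m(n)\leq(1+o(1))(n+1)^2$. In the other direction, complete intersections of Fermat hypersurfaces show that $m(n)$ is at least
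\[
\cF(n):=n+\left\lceil\frac{1+\sqrt{8n+9}}{2}\right\rceil ,
\]
the largest $k$ with $\binom{k-n}{2}<k$. They proved that these examples are optimal among quasismooth weighted complete intersections, and expected them to be optimal among all Fano varieties \cite[Theorem 5.1 and Example 8.1]{EJM}. This is known for $n\leq 3$ \cite{DI09,Pro}.

Koll\'ar and Zhuang \cite{KZ} improved the upper bound to $m(n)\leq 4n+1$, the best bound we know of in the literature. Both upper bounds come from restrictions on $p$-subgroups; see \cite{Xu,Hau} for related results. Such restrictions alone cannot give less than $2n$, because every Sylow subgroup of $S_{2n}$ acts faithfully on $\pp^n$. We prove the expected formula in all large dimensions.

\begin{introthm}\label{thm:fano}
For every sufficiently large $n$, we have
\[
m(n)=n+\left\lceil\frac{1+\sqrt{8n+9}}{2}\right\rceil .
\]
\end{introthm}

The upper bound is a special case of a birational statement about alternating groups.

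\begin{introthm}\label{thm:rc}
There is a constant $k_0$ with the following property. Let $k\geq k_0$, and let $X$ be a rationally connected variety of dimension $n\leq k$. If $A_k$ embeds in $\Bir(X)$, then
\[
\binom{k-n}{2}<k .
\]
\end{introthm}

Some restriction on $k$ is necessary here (Example~\ref{ex:small}). We do not compute $k_0$, so the equality $m(n)=\cF(n)$ remains open in finitely many dimensions.

\subsection{Singularities and essential dimension}
The local analog of Theorem~\ref{thm:fano} replaces the quadratic bound of \cite[Theorem 2]{EJM} by an exact value.

\begin{introthm}\label{thm:klt}
For every sufficiently large $n$, the largest symmetric group acting faithfully on an $n$-dimensional klt singularity has degree $\cF(n-1)$.
\end{introthm}

Buhler and Reichstein \cite{BR97} showed that the essential dimension of $S_k$ lies between $\lfloor k/2\rfloor$ and $k-3$ for $k\geq5$. Duncan \cite{Dun10} raised the lower bound to $\lfloor (k+1)/2\rfloor$ for $k\geq7$.

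\begin{introthm}\label{thm:ed}
For $k\geq k_0$, we have $\ed(S_k)\geq\ed(A_k)>k-\sqrt{2k}-\frac12$.
\end{introthm}

\subsection{Outline}
On a Fermat complete intersection, the linear relations among the differentials $dx_1,\dots,dx_k$ are the rows $(x_1^a,\dots,x_k^a)$ of a Vandermonde matrix. The degree of its minors accounts for the binomial coefficient in Theorem~\ref{thm:rc}. We recover this structure on a minimal counterexample.

Section~\ref{sec:prelim} contains the reduction to a minimal counterexample and other preliminaries. In Section~\ref{sec:sections}, we construct linear systems indexed by the subsets of $\{1,\dots,k\}$. In Section~\ref{sec:subspaces}, we convert them into subsheaves of $\Omega_X$ of controlled degree. In Section~\ref{sec:lines}, we pass from subsets to single letters, and obtain rank one sheaves that play the role of the $dx_i$. In Section~\ref{sec:curves}, the relations among these sheaves give an equivariant map to $M_{0,k}$. In Section~\ref{sec:sharp}, we find the coordinates $x_i$ and prove the theorems by an exact computation of degrees. Section~\ref{sec:ex} has examples and questions.

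\subsection*{Notation}
All varieties are complex. We write $[k]=\{1,\dots,k\}$ and call its elements \emph{letters}. For $T,J\subset[k]$ we put $t=|T|$ and $j=|J|$. The complement of $T$ is $T^c$, the alternating group on $T$ is $A_T$, and $Ti$ stands for $T\cup\{i\}$. We write $y_+=\max(y,0)$. For subspaces $V,W$ of a ring, $VW$ is the span of the products.

\section{Preliminaries}\label{sec:prelim}

In this section, we set up the proof of Theorem~\ref{thm:rc} and collect facts about slopes, linear systems, and filtrations.

\subsection{A minimal counterexample}
We use the following result of Koll\'ar and Zhuang.

\begin{theorem}[{\cite[Section 5]{KZ}}]\label{thm:KZ}
If $A_j$ acts faithfully on a rationally connected variety of dimension $d$, then $j\leq 4d+3$.
\end{theorem}

Let $G=A_k$, and let $n$ be the least dimension of a rationally connected variety with a faithful birational $G$-action. Suppose that Theorem~\ref{thm:rc} is false. Then, for infinitely many $k$,
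\begin{equation}\label{eq:counter}
n<k,\qquad \binom{k-n}{2}\geq k,\qquad\text{and hence}\qquad k-n>\sqrt{2k}.
\end{equation}
We assume this until we reach a contradiction in Section~\ref{sec:sharp}. All asymptotic notation refers to $k\to\infty$ along this sequence, and is uniform in the subsets of $[k]$ involved. We write
\[
y\preceq y'\ \text{ if }\ y\leq k^{o(1)}y',\qquad\qquad y\lessapprox y'\ \text{ if }\ y\leq k^{o(k)}y'.
\]

Regularize the action and run an equivariant minimal model program. Since $G$ is simple, it acts faithfully on the base or on the general fiber of the resulting Mori fiber space. By minimality of $n$, the base is a point. Thus $G$ acts faithfully on a terminal Fano variety $X$ of dimension $n$. Minimality also gives the following property.
\begin{itemize}
\item[(M)] If $X\dashrightarrow Y$ is dominant and equivariant, and $G$ acts nontrivially on $Y$, then $\dim Y=n$.
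\end{itemize}
We put $\kk=\cc(X)$, $\Omega=\Omega_{\kk/\cc}$, and $H=-K_X$.

\subsection{Slopes}
We consider torsion-free sheaves on $X$ up to codimension two. The degree of a sheaf or divisor is a fixed positive multiple of its intersection number with $H^{n-1}$; the multiple is chosen in Section~\ref{sec:sections}. Harder--Narasimhan filtrations are compatible with tensor products, and with restriction to a general complete intersection curve of high degree \cite{HL10,Fle84}.

By \cite[Theorem 1.4]{Ou}, on a $\qq$-factorial log canonical variety with nef anticanonical class, every torsion-free quotient of the tangent sheaf has nonnegative degree on every movable curve class. Applying this to a small $\qq$-factorialization of $X$, we get
\[
\mu_{\max}(\Omega_X^{\otimes i})\leq0\qquad\text{for all }i\geq0 .
\]
We identify a $\kk$-subspace of $\bigoplus_i\Omega^{\otimes i}$ with the corresponding saturated subsheaf. For $N\subset\Omega$, we put $h(N)=-\deg N\geq0$. We also use a consequence of Markov's inequality.
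\begin{itemize}
\item[(HN)] If a sheaf of rank $r$ has $\mu_{\max}\leq\mu_0$ and slope at least $\mu_0-\mu$, then the part of its Harder--Narasimhan filtration with slopes at least $\mu_0-2\mu$ has rank at least $r/2$.
\end{itemize}

\subsection{Linear systems}
Using a $G$-invariant rational $n$-form, we regard $R_m=H^0(X,mH)$ as a $G$-stable subspace of $\kk$. Kawamata--Viehweg vanishing on a log resolution gives the following form of Nadel's theorem.
\begin{itemize}
\item[(V)] Let $0\leq\Delta\sim_\qq\tau'H$ with $\tau'<m+1$. If a smooth point $x$ is isolated in the non-klt locus of $(X,\Delta)$, then some section of $mH$ is nonzero at $x$ and vanishes at all other smooth points of $X$ in that locus.
\end{itemize}

Let $V$ be a finite-dimensional $\cc$-space of sections or rational functions. For $\Sigma\subset X$, let $\rk_\Sigma V$ be the dimension of the restriction of $V$ to $\Sigma$. For a subgroup $\Gamma\subset G$, let $\rk_\Gamma V$ be this number for a general $\Gamma$-orbit. By Galois theory, it is the dimension of the $\kk^\Gamma$-span of $V$. In particular,
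\begin{equation}\label{eq:product}
\dim VW\geq\rk_\Gamma V\cdot\dim W\qquad\text{for } W\subset\kk^\Gamma .
\end{equation}
It is also the dimension of the $\kk$-span of the functions $g\mapsto g(f)$ on $\Gamma$, for $f\in V$. This span is stable under the semilinear left translation action of $\Gamma$. So if it contains a function with support $\{1\}$, then $\rk_\Gamma V=|\Gamma|$.

Let $\gr V\subset\Sym\Omega$ be the space of leading forms of the Taylor expansions of elements of $V\otimes\kk$ at the generic point. Let $\gr^{\leq M}V$ be its part of degree at most $M$. Vanishing to order greater than $M$ at a smooth point imposes at most $\dim\gr^{\leq M}V\leq\binom{M+n}{n}$ conditions on $V$. Differentiating with respect to the point, as in \cite{EKL95}, shows that $\gr V$ is closed under partial derivatives.

\subsection{Weights}
A \emph{weight} on a finite-dimensional vector space is a real function of the form $a(\sum y_\nu e_\nu)=\max\{a_\nu: y_\nu\neq0\}$ for some basis $(e_\nu)$. It is equivalent to the filtration by the subspaces $\{a\leq\theta\}$. Any two weights $a,a'$ have a common such basis, and the multiset of pairs $(a_\nu,a'_\nu)$ does not depend on its choice. We always compare two weights in a common basis.

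The formulas $\langle a,a'\rangle=\sum a_\nu a'_\nu$ and $\|a-a'\|^2=\sum(a_\nu-a'_\nu)^2$ define a pairing and a metric on the set of weights. This metric is CAT(0) \cite{Cor}. Reshetnyak's quadruple inequality (see \cite{BN08}) therefore gives
\begin{equation}\label{eq:quad}
\bigl|\langle a,b\rangle-\langle a',b\rangle-\langle a,b'\rangle+\langle a',b'\rangle\bigr|\leq\|a-a'\|\,\|b-b'\| .
\end{equation}

A weight extends to tensors: the weight of a monomial in the $e_\nu$ is the sum of the weights of its factors, and the weight of a tensor is the largest weight of its monomials. We put $\det a=\prod a_\nu$ and $\psi(u)=e^{-u}-1+u$. Note that
\[
\psi(u)\geq|u|-1\qquad\text{and}\qquad\psi(u)\geq u^2/(2+u_+).
\]
The next lemma is in the spirit of the optimal filtrations of Kempf \cite{Kem78} and Ramanan--Ramanathan \cite{RR84}.

\begin{lemma}\label{lem:optimal}
Let $P\subset\bigoplus_i\Omega^{\otimes i}$ be a finite-dimensional subspace, and let $M,\Theta>0$. Call a weight $a$ on $\Omega\otimes\overline{\kk}$ \emph{admissible} if $0<a_\nu\leq\Theta$ for all $\nu$ and all elements of $P$ have weight at most $M$. There is a unique admissible weight $a$ of largest determinant. It is defined over $\kk$, and the following hold.
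\begin{enumerate}
\item If $a'$ is admissible, then $\sum_\nu\psi(\log(a_\nu/a'_\nu))\leq\log(\det a/\det a')$.
\item If $\mu_{\min}(P)\geq-\kappa M$ with $\kappa>0$, and $0<2\theta_0\leq\Theta$, then $h(\{a\leq\theta\})\leq2\kappa n\theta_0$ for some $\theta\in[\theta_0,2\theta_0]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each basis, admissibility is given by linear inequalities, and only finitely many systems of inequalities occur. So the maximum exists. It is unique by strict concavity of $\log\det$ in a common basis, and hence is Galois invariant. Differentiating along the segment from $a$ to $a'$ gives
\begin{equation}\label{eq:firstorder}
\textstyle\sum_\nu a'_\nu/a_\nu\leq n,
\end{equation}
which is equivalent to (1).

For (2), choose a basis adapted to $a$ and to the Harder--Narasimhan filtrations of its graded pieces. Let $-h_\nu$ be the slope attached to $e_\nu$. The image of $P$ in the graded piece of weight $M$ of the tensor algebra has $\mu_{\min}\geq-\kappa M$. Hence, in every monomial of weight exactly $M$ that occurs in $P$, the numbers $h_\nu$ of the factors add up to at most $\kappa M$.

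Put $h'_\nu=h_\nu$ if $a_\nu<\Theta$, and $h'_\nu=\min(h_\nu,0)$ otherwise. The weight with values $(1-\epsilon)a_\nu+\epsilon h'_\nu/\kappa$ is then admissible for small $\epsilon>0$. So \eqref{eq:firstorder} gives $\sum h'_\nu/a_\nu\leq\kappa n$. Moreover $\sum h'_\nu\geq0$, since this sum is $h(N)$ for a subspace $N$. Therefore
\[
\int_0^\Theta h(\{a\leq\theta\})\,\frac{d\theta}{\theta^2}=\sum_\nu h'_\nu\Bigl(\frac1{a_\nu}-\frac1\Theta\Bigr)\leq\kappa n .
\]
The integrand is nonnegative, and (2) follows.
\end{proof}

\section{Sections and orbits}\label{sec:sections}

In this section, we find a degree $m_1$ at which $R_{m_1}$ contains representations of exponential size and no larger ones. We then estimate the growth of linear systems beyond this degree.

\subsection{Isolating a general point}
Let $\tau$ be the infimum of the numbers $\tau'$ such that every point of some dense open set is isolated in the non-klt locus of an effective divisor $\Delta\sim_\qq\tau'H$. Applying (V) with $m=0$ to the sum of two such divisors shows that $\tau\geq1/2$. The proof of the next lemma adapts Zhuang's construction of minimal destabilizing centers \cite{Zhu21}, which uses the bases compatible with two filtrations of \cite{AZ22}.

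\begin{lemma}\label{lem:isolate}
If $W\subset R_m$ is an irreducible $G$-submodule and $\dim W\geq2\binom{M+n}{n}$ with $M\geq1$, then $\tau\leq2nm/M$.
\end{lemma}

\begin{proof}
For a basis $\mathcal B$ of $W$, let $D_{\mathcal B}\sim_\qq mH$ be the average of the divisors of its elements. The function $x\mapsto\min_{\mathcal B}\operatorname{lct}_x(D_{\mathcal B})$ is constructible, so it has a constant value $\delta$ on a smooth invariant dense open set $X^\circ$. At any point, some basis has half of its elements vanishing to order greater than $M$. Hence $\delta\leq2n/M$.

All the pairs $(X^\circ,\delta D_{\mathcal B})$ are log canonical. Call their log canonical centers simply \emph{centers}. The order of $D_{\mathcal B}$ along a valuation is largest when $\mathcal B$ is adapted to it, and some basis is adapted to any two given valuations. So any two centers belong to a common pair, and their intersection is a union of centers \cite[Theorem 1.1]{Amb11}. Thus each $x\in X^\circ$ lies on a unique minimal center $Z_x$.

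The centers form finitely many algebraic families, so after shrinking $X^\circ$ we may assume that $\dim Z_x$ is constant. Then $y\in Z_x$ implies $Z_y=Z_x$, and the $Z_x$ are the fibers of an equivariant rational map. Suppose that $\dim Z_x>0$. By (M), a general $Z_x$ is $G$-invariant. The sections in $W$ that vanish on it form a nonzero proper submodule, a contradiction. Hence $Z_x=\{x\}$.

Now add a small multiple of a sum of general ample divisors through $x$, and decrease $\delta$ by a much smaller amount. This makes $x$ an isolated non-klt point, so $\tau\leq\delta m$.
\end{proof}

From now on, $X^\circ$ is a smooth dense open set whose points $x$ are isolated non-klt points of divisors $\Delta_x\sim_\qq\tau'H$, with $\tau'<\tau+1$.

\begin{lemma}\label{lem:comparison}
Let $V\subset R_m$, $\Sigma\subset X^\circ$, and $M\geq1$. For every integer $m'\geq\tau+nm/M$,
\[
\rk_\Sigma V\leq\dim\gr^{\leq M}V\cdot\rk_\Sigma R_{m'} .
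\]
\end{lemma}

\begin{proof}
Choose successively points $x_i\in\Sigma$ and sections $f_i\in V$ such that $f_i(x_i)\neq0$ and $f_i$ vanishes to order greater than $M$ at $x_1,\dots,x_{i-1}$. This is possible for at least $\rk_\Sigma V/\dim\gr^{\leq M}V$ steps. The non-klt locus of $\Delta_{x_i}+\frac nM\{f_i=0\}$ contains $x_1,\dots,x_i$, and $x_i$ is isolated in it. By (V), a section of $m'H$ vanishes at $x_1,\dots,x_{i-1}$ and not at $x_i$. These sections are linearly independent on $\Sigma$.
\end{proof}

Let $m_1$ be the least integer $m\geq2\tau+2$ with $\rk_GR_m\geq2^k$. We put
\[
R=R_{m_1},\qquad r_1=\dim R,
\]
and we normalize degrees by $\deg(m_1H)=k$. Lemma~\ref{lem:comparison} with $\Sigma=X^\circ$ and $m'=m_1$ gives
\begin{equation}\label{eq:jets}
\dim V\leq r_1\dim\gr^{\leq M}V\qquad\text{for }V\subset R_m\text{ and }M=\lceil2nm/m_1\rceil .
\end{equation}
Taking $V=R_m$ and letting $m\to\infty$, we get
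\begin{equation}\label{eq:volume}
(m_1H)^n\leq(2n)^nr_1 .
\end{equation}

\begin{lemma}\label{lem:types}
Every irreducible submodule of $R$ has dimension $e^{O(k)}$, and one of them has dimension at least $2^{k/3}$.
\end{lemma}

\begin{proof}
An irreducible submodule injects into the functions on a general orbit. So $\rk_GR$ lies between the largest dimension of an irreducible representation that occurs in $R$ and the sum of the squares of these dimensions. Since $G$ has $e^{O(\sqrt k)}$ irreducible representations, the second claim follows.

If $m_1<2\tau+3$, then $m_1<8\tau$, and the first claim follows from Lemma~\ref{lem:isolate} with $M=16n$. Otherwise $\rk_GR_{m_1-1}<2^k$, and Lemma~\ref{lem:comparison} with $M=2n$ gives $\rk_GR\leq\binom{3n}{n}2^k$.
\end{proof}

\subsection{Separating orbits}
Put $l=\lceil\log k\rceil$, $b=\lfloor k/l^2\rfloor$, and $s=\lfloor b/l\rfloor$. A \emph{block} is a set of $b$ letters. We write $S^\lambda$ for the Specht module of a Young diagram $\lambda$.

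\begin{lemma}\label{lem:blocks}
There is $k_1=o(k)$ with the following property. Let $B_1,B_2,\dots$ be disjoint blocks whose union misses at least $k_1$ letters, and let $\Gamma=\prod_aA_{B_a}$. Then $\dim R^\Gamma\gtrapprox r_1$. Moreover, the subspace $V_a\subset R$ fixed by $\prod_{a'\neq a}A_{B_{a'}}$ contains an irreducible $A_{B_a}$-module $S^\mu$ with $\mu_1=b-s$.
\end{lemma}

\begin{proof}
An irreducible submodule of $R$ is the restriction of some $S^\lambda$, or one of its two halves. The two halves are conjugate under a transposition outside the blocks, so they have the same restriction to $\Gamma$. We may therefore work with $S^\lambda$.

Let $u$ be the number of boxes of $\lambda$ outside the first $l$ rows and the first $l$ columns. Suppose that $u_d>0$ of them lie on the $d$-th antidiagonal. Then the $(d-l)$-th antidiagonal has at least $\max(u_d,l)$ boxes. Filling the antidiagonals one after another, each in any order, gives $\dim S^\lambda\geq(l/e)^u$. So $u=O(k/\log l)$ by Lemma~\ref{lem:types}. Take $k_1=o(k)$ larger than $u+4lb$ for all $\lambda$ that occur.

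A subdiagram with at least $k_1$ boxes has a first row or column of length at least $2b$. So we can remove a horizontal strip from its last $b$ columns, or a vertical strip from its last $b$ rows. This does not touch any subdiagram with $b$ boxes. Repeat this once for each block. By Pieri's rule, $S^\lambda$ has a nonzero $\Gamma$-fixed vector. Together with Lemma~\ref{lem:types}, this proves the first claim. In the same way, $V_a$ contains $S^\mu$ for every $\mu\subset\lambda$ with $b$ boxes and $\mu_1=b-s$.

To find such a $\mu$, take $\lambda$ with $\dim S^\lambda\geq2^{k/3}$. After transposing we have $\lambda_1\geq2b$. Since $\dim S^\lambda\leq k^{k-\lambda_1}$, we also have $k-\lambda_1\geq s$.
\end{proof}

\begin{lemma}\label{lem:separate}
In the setting of Lemma~\ref{lem:blocks}, choose disjoint subsets of $B_a$, called \emph{cells}, each of size at most $L$, whose union misses at least $2s$ letters of $B_a$. Let $\Lambda$ be the product of the alternating groups on the cells. Then $\rk_\Lambda V_a^{Ll^3}=|\Lambda|$.
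\end{lemma}

\begin{proof}
Put $\sigma=2s$ and $s'=\lfloor s/(5l)\rfloor$. Fix $\sigma$ letters of $B_a$, and let $V\subset S^\mu$ be the subspace fixed by the even permutations of the others. By the branching rule, $\dim V\geq\binom{2s}{s}\geq2^s$. For $f\in V$ and $g\in A_{B_a}$, the element $g(f)$ depends only on the ordered tuple $z$ of images of the $\sigma$ letters; call it $f_z$. Let $\mathcal H$ be the $\kk$-span of the functions $z\mapsto f_z$. Since $S^\mu$ is irreducible, $\dim\mathcal H=\dim V$.

For each tuple of length less than $\sigma$, choose independently a uniformly random order on the remaining letters of $B_a$. These choices order the $\sigma$-tuples lexicographically. Given $z$, join the index $i$ to a letter $y\notin z$ if $y$ precedes $z_i$ in the order attached to $(z_1,\dots,z_{i-1})$. Call $z$ \emph{poor} if this bipartite graph has no matching of size $s'$.

By K\H{o}nig's theorem, the edges for a poor tuple are covered by $s'$ indices and $s'$ letters. At every other index, $z_i$ precedes at least $b-2\sigma$ prescribed letters. So the expected number of poor tuples is at most
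\[
b^\sigma\, b^{2s'}(b-2\sigma)^{s'-\sigma}\leq b^{3s'}(1-2\sigma/b)^{-\sigma}<2^s .
\]
On the other hand, exactly $\dim\mathcal H$ tuples occur as the first point of the support of an element of $\mathcal H$. For some choice of orders, one of these is not poor. We obtain $\varphi\in\mathcal H$, a tuple $z$, indices $i_1<\dots<i_{s'}$, and distinct letters $y_\nu\notin z$ such that $\varphi(z)\neq0$ and
\begin{equation}\label{eq:pattern}
\varphi(z')=0\quad\text{if, for some $\nu$, we have $z'_i=z_i$ for all $i<i_\nu$ and $z'_{i_\nu}=y_\nu$.}
\end{equation}
Acting by $A_{B_a}$, we get such a function for any choice of the distinct letters $z_i$ and $y_\nu$.

Now take at most $s'$ disjoint pairs $u_\nu<y_\nu$, each inside a cell, with $u_1<u_2<\cdots$. Put $z_{i_\nu}=u_\nu$ for these $\nu$, and fill the rest of $z$ with letters outside the cells. The function $g\mapsto\varphi(gz)$ on $\Lambda$ is a $\kk$-combination of the functions $g\mapsto g(f_z)$, where $f_z\in V_a$. It is nonzero at $1$. By \eqref{eq:pattern}, it vanishes at $g$ if the least letter moved by $g$ is some $u_\nu$ and $g(u_\nu)=y_\nu$.

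The pairs inside cells can be divided into at most $L\lceil b/s'\rceil\leq Ll^3$ such collections. The product of the corresponding functions has support $\{1\}$.
\end{proof}

\begin{proposition}\label{prop:systems}
Fix $0<\vartheta<1$, and put $L=\lceil k^\vartheta\rceil$. For every $T\subset[k]$ there is a subspace $W_T\subset R_m$, with $m_1\leq m\preceq Lm_1$, such that the following hold.
\begin{enumerate}
\item $\dim W_T\gtrapprox r_1L^t$, and $W_T$ is fixed pointwise by a subgroup of index $\lessapprox1$ in $A_{T^c}$.
\item If $W'\subset W_T$ and $W''\subset W_{T^c}$ have at least half the dimension of these spaces, then $\dim W'W''\gtrapprox r_1L^k$.
\end{enumerate}
Moreover, there is an integer $e\preceq k$ such that $\rk_{\Gamma'}R^e\gtrapprox|\Gamma'|$ for every subgroup $\Gamma'\subset G$.
\end{proposition}

\begin{proof}
Choose blocks as in Lemma~\ref{lem:blocks}, each inside $T$ or $T^c$, that cover $k-o(k)$ letters. Use the same blocks for $T$ and $T^c$. In each block, choose as many cells of size $L$ as Lemma~\ref{lem:separate} permits. Let $\Lambda_T$ be the product of the alternating groups on the cells in $T$, so that $|\Lambda_T|\gtrapprox L^t$.

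Each $V_a$ is fixed by the groups of the other blocks. So the product of the spaces $V_a^{Ll^3}$, over the blocks in $T$, has full rank for $\Lambda_T$. Choose a subspace $U_T$ of this product with $\dim U_T=\rk_{\Lambda_T}U_T=|\Lambda_T|$, and put $W_T=U_TR^\Gamma\cong U_T\otimes R^\Gamma$. This gives (1).

Filter $W_T$ by a complete flag in $U_T$. At least half of the induced graded pieces of $W'$ are nonzero, so $\rk_{\Lambda_T}W'\geq|\Lambda_T|/2$. Since $\Lambda_T$ fixes $W''$, part (2) follows from \eqref{eq:product}.

Finally, use one cell of size $b-2s$ in each block. We get a subgroup $\Lambda\subset G$ of index $\lessapprox1$ and an integer $e\preceq k$ with $\rk_\Lambda R^e=|\Lambda|$. Then $\rk_{\Gamma'}R^e\geq|\Gamma'\cap\Lambda|\gtrapprox|\Gamma'|$.
\end{proof}

We will use the following estimate. If $M\preceq Lk$ and $r\leq n$, then the number of monomials of degree at most $M$ in $r$ variables is
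\begin{equation}\label{eq:monomials}
\binom{M+r}{r}\lessapprox L^r .
\end{equation}

\begin{proposition}\label{prop:upper}
We have $n=k-o(k)$. Furthermore, let $L$ be as in Proposition~\ref{prop:systems}, and let $D$ be a Weil divisor with $\deg D\preceq Lk$. Then $h^0(X,D)\lessapprox r_1L^k$.
\end{proposition}

\begin{proof}
By \eqref{eq:jets}, we have $\dim\gr^{\leq M}W_{[k]}\gtrapprox L^k$ with $M\preceq Lk$. Consider the exponents of leading monomials at a general point, for a monomial order that refines the order of vanishing. By \eqref{eq:monomials}, some leading exponent of $W_{[k]}$ has a support $\mathsf S$ of size $k-o(k)$. In particular $n=k-o(k)$.

Since $\gr W_{[k]}$ is closed under derivatives, all points of $\{0,1\}^{\mathsf S}$ are leading exponents of $W_{[k]}$. By (M), the map defined by $R$ is generically finite, so $0$ and the unit vectors are leading exponents of $R$. Put $V=H^0(X,D)\,W_{[k]}\,R$, which we may assume to be nonzero. The convex hull of its leading exponents contains $h^0(X,D)$ non-overlapping translates of the box $[0,1]^{\mathsf S}\times[0,1/n]^{n-|\mathsf S|}$.

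Let $\mathcal M$ be the moving part of $V$ on a resolution. By the theory of Newton--Okounkov bodies \cite{KK12}, the volume of this convex hull is at most $\mathcal M^n/n!$. So $h^0(X,D)\lessapprox\mathcal M^n/n!$. The Khovanskii--Teissier inequality gives $\mathcal M^n\leq(\deg\mathcal M/k)^n(m_1H)^n$. Since $\deg\mathcal M\preceq Lk$, we conclude by \eqref{eq:volume}.
\end{proof}

\section{Subspaces of differentials}\label{sec:subspaces}

In this section, we construct substitutes for the spans of the differentials $dx_i$ with $i\in T$.

\begin{proposition}\label{prop:subspaces}
There are subspaces $N_T\subset\Omega$, for $T\subset[k]$, such that $h(N_T)\preceq k$ and
\[
\dim(gN_S\cap N_T)=|gS\cap T|+o(k)\qquad\text{for all $S,T\subset[k]$ and $g\in G$.}
\]
\end{proposition}

By a diagonal argument, it suffices to fix a small $\epsilon>0$ and obtain $h(N_T)\leq k^{1+\epsilon}$ with errors $O(\epsilon k)$. We put $L=\lceil k^\epsilon\rceil$ throughout this section. A \emph{tangent subspace} is a subspace of $\Omega^*\otimes\overline\kk$, the tangent space at the geometric generic point. The use of B\'ezout's theorem in the next lemma is similar to that in \cite{AI20}.

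\begin{lemma}\label{lem:thin}
Let $W\subset R_m$, with $m_1\leq m\preceq Lm_1$ and $\dim W\geq5^kr_1$. Suppose that $W$ is fixed pointwise by a subgroup $\Gamma$ of order $\gtrapprox k^{k-t}$. Then there is $W'\subset W$ of codimension at most $4^nr_1$ for which there exist
\begin{enumerate}
\item a covering family of subvarieties $Z\subset X$ with $\dim Z\geq k-t-2\epsilon k$ and $\rk_ZW'\leq4^n$;
\item a tangent subspace $A$ with $\dim A\geq k-t-2\epsilon k$, such that all derivatives of order $2n$ along $A$ annihilate $\gr W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the image of $X$ under the map defined by $W$, and put $n'=\dim B$. A general fiber contains a general $\Gamma$-orbit. Let $Y$ be the image, under the generically finite map defined by $R$, of the components of the fiber that meet this orbit.

Chardin's theorem \cite{Cha89} bounds the Hilbert function in degree $e$ of a reduced projective scheme of pure dimension $d$ by its degree times $\binom{e+d}{d}$. With the last part of Proposition~\ref{prop:systems}, this gives $\deg Y\gtrapprox k^{k-t}$. Intersecting the moving parts of $W$ and $R$ gives $\deg B\cdot\deg Y\leq(mH)^n$. By \eqref{eq:volume},
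\[
\deg B\lessapprox r_1k^{t+\epsilon k}.
\]

Take general points $y_1,\dots,y_{r_1}\in B$, and consider the sections in $W$ with multiplicity at least $n$ at all of them. Their base locus has the same codimension $c$ at each $y_i$. Since $r_1$ is less than the codimension of $B$, the span of the $y_i$ meets $B$ in a finite set. Intersect $B$ with $c$ general sections of the above kind, and with $n'-c$ general hyperplanes through the $y_i$. Each $y_i$ is an isolated intersection point of multiplicity at least $n^c$. So $r_1n^c\leq\deg B$, and $c\leq t+\epsilon k+o(k)$.

Let $W'$ consist of the sections with multiplicity at least $n$ at $y_1,\dots,y_{r_1-1}$. Through a general point $x\in X$, there is then a subvariety $Z$ of codimension at most $c$ on which every section of $W'$ with multiplicity at least $n$ at $x$ vanishes. This gives (1).

Let $\mathsf C$ be the tangent cone of $Z$ at $x$. All forms of degree at least $n$ in $\gr W'$ vanish on $\mathsf C$. As $\gr W'$ is closed under derivatives, it is annihilated by $\partial_u^n$ for every $u\in\mathsf C$. Hence it is annihilated by $\partial_u^{2n}$ for every $u$ in the closure of $\mathsf C-\mathsf C$. This closure contains the tangent space $A$ to $\mathsf C_{\rm red}$ at a general point. Since $2n$-th powers span $\Sym^{2n}A$, we get (2).
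\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subspaces}]
Put $N_T=0$ if $t<\epsilon k$. In Steps 1--4, all sets have at least $\epsilon k$ elements. We write $N\subset_\epsilon N'$ if $\dim N/(N\cap N')=O(\epsilon k)$, and we call two subspaces \emph{close} if this holds in both directions. Let $W'_T$, $Z_T$, and $A^T$ be given by Lemma~\ref{lem:thin} for $W_T$.

\smallskip
\textit{Step 1}: We bound the dimension of thin subspaces.

Let $V\subset R_m$ with $m\preceq Lm_1$. Let $A,A'$ be tangent subspaces on which the restrictions of $\gr V$ have dimension $e^{O(k)}$. The dual of $\gr V$ is a quotient of the algebra $\Sym\Omega^*$, and the images of $\Sym A$ and $\Sym A'$ in it have dimension $e^{O(k)}$. So \eqref{eq:jets} and \eqref{eq:monomials} give
\begin{equation}\label{eq:count}
\dim V\lessapprox r_1L^{\,n-\dim(A+A')} .
\end{equation}
Call $A$ \emph{thin} for $W$ if, for some $W'\subset W$ of codimension at most $4^nr_1$, the restriction of $\gr W'$ to $A$ has dimension at most $8^n$. By \eqref{eq:count}, two thin subspaces for $W_T$ span a space of dimension at most $k-t+o(k)$. The subspace $A^T$ is thin for $W_T$. Hence $\dim A^T=k-t+O(\epsilon k)$, and
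\begin{equation}\label{eq:thin}
A\subset_\epsilon A^T\qquad\text{for every $A$ that is thin for $W_T$.}
\end{equation}

\smallskip
\textit{Step 2}: We find $N_T$ close to $(A^T)^\perp$ with $h(N_T)\leq k^{1+\epsilon}$.

Let $W_T\subset R_m$ and $M=\lceil2nm/m_1\rceil$. The twist of $\gr^{\leq M}W'_T$ by $mH$ is the graded sheaf of the image of $W'_T\otimes\oo_X$ in the sheaf of $M$-jets. So it has nonnegative degree. By (HN) and \eqref{eq:jets}, there is $P\subset\gr^{\leq M}W'_T$ with $\dim P\gtrapprox L^t$ and $\mu_{\min}(P)\geq-2\deg(mH)\geq-2M$.

Apply Lemma~\ref{lem:optimal} to $P$, with the bounds $M'=M+2nL$ and $\Theta=L$. Let $a$ be the optimal weight. Counting the monomials of weight at most $M'$ gives
\[
\dim P\leq e^n\prod_\nu\bigl(1-e^{-na_\nu/M'}\bigr)^{-1}\leq\frac{(2eM'/n)^n}{\det a}.
\]
Thus $\det a\lessapprox L^{k-t}$. Let $a'$ be the weight equal to $1$ on $(A^T)^\perp$ and to $L$ elsewhere. It is admissible by Lemma~\ref{lem:thin}(2), and $\det a'\geq L^{k-t-2\epsilon k}$. So Lemma~\ref{lem:optimal}(1) gives $\sum|\log(a_\nu/a'_\nu)|=O(\epsilon k\log L)$.

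It follows that $\{a\leq\theta\}$ is close to $(A^T)^\perp$ for all $\theta\in[\sqrt L,2\sqrt L]$. By Lemma~\ref{lem:optimal}(2), one of these subspaces has $h\leq4n\sqrt L$. We take it as $N_T$.

\smallskip
\textit{Step 3}: We show that $gN_S\subset_\epsilon N_T$ if $gS\subset T$.

The product $g(W_S)W_T$ is fixed by a subgroup of index $\lessapprox1$ in $A_{T^c}$. Let $A$ be the subspace that Lemma~\ref{lem:thin}(2) gives for this product. Each factor embeds in the product through multiplication by a fixed section, so $A$ is thin for both $g(W_S)$ and $W_T$. By \eqref{eq:thin} and a comparison of dimensions, $A$ is close to $A^T$ and $A\subset_\epsilon gA^S$. The claim follows by taking annihilators.

\smallskip
\textit{Step 4}: We show that $\dim(N_T\cap N_{T^c})=O(\epsilon k)$.

Take general members $Z_T$ and $Z_{T^c}$ of the two covering families through a general point. Their tangent spaces $A$ and $A'$ there are thin for $W_T$ and $W_{T^c}$, respectively. So they are close to $A^T$ and $A^{T^c}$.

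Apply generic smoothness to the map from the fiber product over $X$ of the two families to the product of their parameter spaces. It shows that $Z_T\cap Z_{T^c}$ is smooth at our point, with tangent space $A\cap A'$. The space $V=W'_TW'_{T^c}$ has rank at most $16^n$ on this intersection. Hence the restriction of $\gr V$ to $A\cap A'$ has dimension at most $16^n$. By \eqref{eq:count} and Proposition~\ref{prop:systems}(2), we get $\dim(A\cap A')=o(k)$. The claim follows by counting dimensions.

\smallskip
Finally, $\dim N_T=t+O(\epsilon k)$ for all $T$. Step 3, applied to $gS\cap T$, gives the required lower bound on $\dim(gN_S\cap N_T)$. Steps 3 and 4, applied to $gS\setminus T\subset T^c$, give $\dim(gN_S+N_T)\geq|gS\cup T|-O(\epsilon k)$. This is the required upper bound.
\end{proof}

\section{Lines of differentials}\label{sec:lines}

In this section, we extract from the subspaces $N_T$ one line for each letter in a large set. The errors in Proposition~\ref{prop:subspaces} may be much larger than $k-n$, so we need exact statements about ranks. We first introduce terms for the linear relations among such lines.

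\begin{definition}
Let $J\subset[k]$. The group $A_J$ acts semilinearly on the ring $\kk^J$, through its actions on $\kk$ and on $J$. The fixed vectors are called \emph{equivariant}. They form a field $E_J$ of degree $j$ over $F_J=\kk^{A_J}$, with no intermediate fields. A \emph{configuration} on $J$ is an $A_J$-stable $\kk$-subspace $U\subset\kk^J$. By Galois descent, it is spanned by its equivariant vectors.

A \emph{twist} is a family of divisors $(D_i)_{i\in J}$ on $X$ with $gD_i=D_{gi}$ for $g\in A_J$. Given a twist, put $\mathcal U=U\cap\bigoplus\oo_X(D_i)$. The \emph{defect} and the \emph{size} of $U$ are
\[
\dim U\cdot\deg D_i-\deg\mathcal U\qquad\text{and}\qquad\deg D_i-\mu_{\min}(\mathcal U),
\]
respectively. Upper bounds on them are understood to hold for some twist. The \emph{untwisted size} is the size for $D_i=0$.
\end{definition}

The size is nonnegative, and the defect lies between the size and $\dim U$ times the size. The size does not increase under projection to a subset of $J$. The size of $UU'$ is at most the sum of the sizes of $U$ and $U'$.

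\begin{proposition}\label{prop:lines}
On some $J\subset[k]$, there is a configuration of dimension at least $(k-n)/2$, codimension at least $k/6$, and defect $\preceq k$.
\end{proposition}

The comparison of edges with long distances in the proof is modeled on Enflo's inequality for cubes in metric spaces \cite{Enf69}.

\begin{proof}
\textit{Step 1}: We replace the subspaces $N_T$ by weights that vary slowly with $T$.

Let $\Theta\preceq1$ tend to infinity so slowly that $\Theta$ times the error in Proposition~\ref{prop:subspaces} is $o(k)$. Let $P_T$ be the sum of the lines $\det(gN_S)$ in the tensor algebra, over all $g$ and $S$ with $gS\subset T$. Let $a_T$ be the optimal weight of Lemma~\ref{lem:optimal} for $P_T$, with the bounds $M=2k$ and $\Theta$. By uniqueness, $ga_T=a_{gT}$. Put
\[
f_T=\max(0,\log_\Theta a_T),\qquad F_T^\lambda=\{f_T\leq\lambda\}.
\]
Since $-\mu_{\min}(P_T)\preceq k$, Lemma~\ref{lem:optimal}(2) shows that every fixed open interval in $(0,1)$ contains a number $\lambda$ with $h(F_T^\lambda)\preceq k$.

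Let $\chi_T$ be the weight equal to $0$ on $N_T$ and to $1$ elsewhere. The weight $\Theta^{\chi_T}$ is admissible, by the choice of $\Theta$. The $a_T$-weight of $\det N_T$ is at most $2k$, so $\det a_T\leq e^{2k}\det\Theta^{\chi_T}$. Lemma~\ref{lem:optimal}(1) now gives
\begin{equation}\label{eq:shape}
\log_\Theta\det a_T=k-t+o(k),\qquad\|f_T-\chi_T\|^2=o(k).
\end{equation}

For $i\notin T$, the weight $a_{Ti}$ is admissible for $P_T$. Put $\delta_t=\log_\Theta(\det a_T/\det a_{Ti})$. Let $d_\nu\in[-1,1]$ be the coordinates of $f_T-f_{Ti}$ in a common basis. The number $d_\nu\log\Theta$ lies between $0$ and the corresponding coordinate of $\log(a_T/a_{Ti})$. So Lemma~\ref{lem:optimal}(1) gives
\begin{equation}\label{eq:edge}
\sum_\nu\frac{d_\nu^2}{2/\log\Theta+(d_\nu)_+}\leq\delta_t .
\end{equation}

For an interval $\mathsf I\subset[0,1]$, put
\[
\langle f,f'\rangle_{\mathsf I}=\iint_{\mathsf I\times\mathsf I}\dim\bigl(\{f\leq\lambda\}\cap\{f'\leq\lambda'\}\bigr)\,d\lambda\,d\lambda' .
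\]
This is the pairing of the truncations of $f$ and $f'$ to $\mathsf I$, both shifted by $\max\mathsf I$. Truncation does not increase distances, so \eqref{eq:quad} also holds for this pairing. By \eqref{eq:shape} and Proposition~\ref{prop:subspaces},
\[
\langle f_T,f_S\rangle_{\mathsf I}=|\mathsf I|^2\,|T\cap S|+o(k).
\]
The left side depends only on $|T|$, $|S|$, and $|T\cap S|$. Fix $t$ with $0.49k\leq t\leq0.51k-1$, and let the size of the intersection increase in steps of one. We find sets $T,S$ of size $t$, with $0.2k\leq|T\cap S|\leq0.3k$, such that
\begin{equation}\label{eq:increment}
\langle f_{Ti},f_{Si}\rangle_{\mathsf I}-\langle f_{Ti'},f_{Si}\rangle_{\mathsf I}\geq|\mathsf I|^2-o(1)\qquad\text{for distinct }i,i'\notin T\cup S.
\end{equation}

\smallskip
\textit{Step 2}: We show that, for most $t$, adding a letter changes essentially one coordinate.

Take $\mathsf I=[0,1]$ and suppose that $\delta_t\leq2$. For $y\in\{i,i'\}$, put
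\[
\mathsf B(y)=\langle f_{Ty},f_{Si}\rangle_{\mathsf I}-\langle f_T,f_{Si}\rangle_{\mathsf I}-\langle f_{Ty},f_S\rangle_{\mathsf I}+\langle f_T,f_S\rangle_{\mathsf I}.
\]
By symmetry and \eqref{eq:increment}, we have $\mathsf B(i)-\mathsf B(i')\geq1-o(1)$.

By \eqref{eq:edge}, the squares of the negative $d_\nu$ add up to $o(1)$. So by \eqref{eq:quad}, the number $\mathsf B(i')$ changes by $o(1)$ if we replace $f_{Ti'}$ and $f_{Si}$ by their coordinatewise minima with $f_T$ and $f_S$. After this replacement the filtrations are nested, and the integrand defining $\mathsf B(i')$ is nonnegative. Thus $\mathsf B(i')\geq-o(1)$. Using \eqref{eq:quad} and \eqref{eq:edge} again, we get
\begin{equation}\label{eq:sandwich}
1-o(1)\leq\mathsf B(i)\leq\sum_\nu d_\nu^2\leq\bigl(\max_\nu(d_\nu)_++o(1)\bigr)\delta_t .
\end{equation}

Hence $\delta_t\geq1-o(1)$ for all $t$ in our range. By \eqref{eq:shape}, the average of $\delta_t$ over this range is $1+o(1)$. So there are two consecutive values of $t$ with $\delta_t=1+o(1)$. Call these two values \emph{good}.

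For good $t$, \eqref{eq:sandwich} shows that one $d_\nu$ is $1-o(1)$ and that the squares of the others add up to $o(1)$. Let $\xi_{T,i}$ be the corresponding basis vector, and let $\zeta_{Ti,i}$ be the corresponding vector of the dual basis. Then $f_T(\xi_{T,i})=1-o(1)$ and $f_{Ti}(\xi_{T,i})=o(1)$. In particular, for $0.1\leq\lambda$ and $\lambda+0.1\leq\lambda'\leq0.9$,
\begin{equation}\label{eq:rankone}
F_{Ti}^\lambda\longrightarrow\Omega/F_T^{\lambda'}\quad\text{has rank one, and is given by }\omega\mapsto\zeta_{Ti,i}(\omega)\,\xi_{T,i}.
\end{equation}

\smallskip
\textit{Step 3}: We prove two independence statements for good $t$. Put $r=\lceil k/6\rceil$.
\begin{itemize}
\item[(a)] If $|T|=t$, then any $r$ of the $\xi_{T,i}$, for $i\notin T$, are independent modulo $F_T^{0.8}$.
\item[(b)] If $|T|=t+1$, then any $r$ of the $\zeta_{T,i}$, for $i\in T$, are independent on $F_T^{0.2}$.
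\end{itemize}

Take $\mathsf I=[0.8,0.9]$, and take $T,S,i,i'$ as in \eqref{eq:increment}. For $y\in\{i,i'\}$, let $\tilde f_y$ be obtained from $f_T$ by changing the weight of the basis vector $\xi_{T,y}$ to $0$. Then $\|\tilde f_y-f_{Ty}\|=o(1)$. For $\lambda\in\mathsf I$,
\[
\{\tilde f_y\leq\lambda\}=F_T^\lambda\oplus\kk\,\xi_{T,y}=F_T^\lambda+F_{Ty}^{0.1}.
\]
The last expression involves no choices, so $\langle\tilde f_i,f_S\rangle_{\mathsf I}=\langle\tilde f_{i'},f_S\rangle_{\mathsf I}$ by symmetry. Then \eqref{eq:quad} and \eqref{eq:increment} give $\langle\tilde f_i,f_{Si}\rangle_{\mathsf I}>\langle\tilde f_{i'},f_{Si}\rangle_{\mathsf I}$.

Comparing the integrands, we find $\lambda,\lambda'\in\mathsf I$ such that $F_T^\lambda+F_{Si}^{\lambda'}$ contains $\xi_{T,i}$ and does not contain $\xi_{T,i'}$. By symmetry, it contains $\xi_{T,y}$ for every $y\in Si\setminus T$, and there are more than $r$ such letters. So, modulo $F_T^{0.8}$, one of our vectors is outside the span of $r$ others. Acting by $A_{T^c}$ gives (a).

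The weights $1-f_{T^c}$ on $\Omega^*$, defined through dual bases, satisfy the same estimate for pairings and have the same behavior under adding a letter. Statement (a) for them gives (b).

\smallskip
\textit{Step 4}: We estimate degrees and count relations.

Fix $T$ such that $t-1$ and $t$ are good. Choose $\lambda_1\in[0.2,0.3]$, $\lambda_2\in[0.4,0.5]$, and $\lambda_3\in[0.6,0.7]$ such that the subspaces $F_{Ti}^{\lambda_1}$, $F:=F_T^{\lambda_2}$, and $F_{T\setminus i}^{\lambda_3}$ have $h\preceq k$. By \eqref{eq:rankone}, the sheaves
\[
\mathcal N_i^+=\operatorname{im}\bigl(F_{Ti}^{\lambda_1}\to\Omega_X/F\bigr)\quad(i\notin T),\qquad
\mathcal N_i^-=\operatorname{im}\bigl(F\to\Omega_X/F_{T\setminus i}^{\lambda_3}\bigr)\quad(i\in T)
\]
have rank one. Recall that $\mu_{\max}(\Omega_X)\leq0$. So for $N\subset\Omega$, quotients of $N$ have degree at least $-h(N)$, and subsheaves of $\Omega_X/N$ have degree at most $h(N)$.

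By (b), the sheaf $F_{Ti}^{\lambda_1}$ maps generically onto a sum of $r$ conjugates of $\mathcal N_i^+$. Hence $-\deg\mathcal N_i^+\preceq1$. By (a), a sum of $r$ conjugates of $\mathcal N_i^-$ embeds in $\Omega_X/F_{T\setminus i}^{\lambda_3}$. Hence $\deg\mathcal N_i^-\preceq1$. Now consider the maps
\[
\bigoplus_{i\notin T}\mathcal N_i^+\longrightarrow\Omega_X/F,\qquad\qquad\bigoplus_{i\in T}(\mathcal N_i^-)^*\longrightarrow F^* .
\]
Both have rank at least $r$, and both images have degree at most $h(F)$. After an equivariant trivialization of the lines, their kernels are configurations on $T^c$ and $T$ of defect $\preceq k$. The dimensions of the kernels add up to at least $(k-t-n+\dim F)+(t-\dim F)=k-n$. One of them is the required configuration.
\end{proof}

\section{Configurations on rational curves}\label{sec:curves}

In this section, we show that all configurations of small size consist of rational functions on a single curve of genus zero. The method is that of Castelnuovo's theory of points in uniform position (see \cite{Har82}). The sets $J$ below have at least $k/20$ elements, unless we say otherwise.

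\subsection{Growth of configurations}
Let $U$ be a configuration of dimension $d$ on $J$. Its Pl\"ucker coordinates $p_I$, for $I\subset J$ with $|I|=d$, are all nonzero by symmetry. We define the \emph{height} of $U$ by
\[
\hgt(U)=\sum_v\deg v\cdot\min_{c\in\qq^J}\Bigl(\avg_I-\min_I\Bigr)\Bigl(v(p_I)+\sum_{i\in I}c_i\Bigr),
\]
where $v$ runs over the prime divisors of $X$. The height is unchanged by rescaling the coordinates of $\kk^J$ or passing to the annihilator of $U$. It is at most the defect.

\begin{lemma}\label{lem:height}
For any $J\subset[k]$, if $d\geq2$ and $j-d\geq k/100$, then $\min(d,k^{0.99})^2\preceq\hgt(U)$.
\end{lemma}

\begin{proof}
By convexity, the minimizing vectors $c$ can be chosen equivariantly. We get $\qq$-divisors $D_0$ and $D_i$ such that each $\dv(p_I)+D_0+\sum_{i\in I}D_i$ is effective of degree $\hgt(U)$. In particular, the height does not increase if we pass to the vectors that vanish at some letters and delete those letters. So we may assume that $d\leq k^{0.99}$. Suppose that $\hgt(U)\leq d^2k^{-\epsilon}$ along a subsequence, for a fixed $0<\epsilon<1$.

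Write the $p_I$ as the minors of a matrix with equivariant rows. Fix $B_0\subset J$ of size $d$, and put $J'=J\setminus B_0$. By a random choice, the ordered pairs of distinct letters of $J'$ are covered by $q\preceq k^2/d^2$ products $I_\nu\times B_\nu$. Here $I_\nu,B_\nu\subset J'$ are disjoint sets of sizes $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$.

For $g\in A_{J'}$, take the determinant of the columns indexed by $gI_\nu$ and $B_\nu$, and multiply over $\nu$. This function of $g$ has support $\{1\}$. Expanding the columns in $B_\nu$ in terms of those in $B_0$, we write it as a $\kk$-combination of functions $g\mapsto g(f)$, where
\[
f=\prod_\nu p_{I_\nu\cup B'_\nu},\qquad B'_\nu\subset B_0 .
\]
So the span of these monomials has full rank for $A_{J'}$ and for all its subgroups.

Sort the monomials by the number of times that each letter of $B_0$ occurs. There are at most $(q+1)^d\lessapprox1$ classes, and each lies in some $H^0(X,D)$ with $\deg D\preceq k^{2-\epsilon}$. Take $L=\lceil k^{1-\epsilon}\rceil$ and $T=[k]\setminus J'$ in Proposition~\ref{prop:systems}. The span $V$ of some class has rank $\gtrapprox k^{j-d}$ for the subgroup that fixes $W_T$. By \eqref{eq:product} and Proposition~\ref{prop:upper},
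\[
k^{j-d}\,r_1L^{k-(j-d)}\lessapprox\dim VW_T\lessapprox r_1L^k .
\]
This is impossible, since $j-d\geq k/100$.
\end{proof}

Applying Lemma~\ref{lem:height} to Proposition~\ref{prop:lines}, we already obtain
\begin{equation}\label{eq:rough}
k-n\preceq\sqrt k .
\end{equation}

\begin{lemma}\label{lem:growth}
Let $U$ be a configuration of dimension at most $k^{0.99}$ and size at most $\mu$, where $\mu\geq1$. Then $\dim U\preceq\mu$. If $\mu\leq k^{0.6}$, then $\dim U^a\preceq a\mu$ for all $a\geq1$ with $a\mu\leq k^{0.9}$.
\end{lemma}

\begin{proof}
Put $d=\dim U$. The first claim follows from Lemma~\ref{lem:height}, since $\hgt(U)\leq d\mu$. For the second, it is enough to show that $\dim U^a\leq k^{0.99}$.

We begin with $a=2$. Fix $d$ letters, and let $J'$ be their complement in $J$. Let $U_r\subset U$ be the $r$-dimensional subspace of vectors that vanish at the first $d-r$ of them. Subsheaves of $\bigoplus\oo_X(D_i)$ and of its tensor square have nonnegative defect. So $U_r$ has defect at most $d\mu$, and the projection of $U_rU$ to $J'$ has defect at most $2d^2\mu\preceq k^{1.8}$. The dimension of this projection grows by at most $d$ when $r$ grows by one. By Lemma~\ref{lem:height} and induction on $r$, it stays $\preceq k^{0.9}$. Hence $\dim U^2\leq k^{0.99}$.

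For $a\geq2$, Macaulay's theorem on Hilbert functions gives $\dim U^{a+1}\leq(\dim U^a)^{1+1/a}$. If $\dim U^a\preceq a\mu$, then the right side is at most $k^{0.99}$ in our range. We conclude by induction.
\end{proof}

\subsection{The genus}
We next exclude curves of small positive genus.

\begin{lemma}\label{lem:genus}
Let $j$ be odd. Let $Y$ be an integral projective curve over $F_J$ that has a closed point with residue field $E_J$. Suppose that $h^1(\oo_Y)$ and the number of geometric components of $Y$ are $o(k)$. Then $Y$ is smooth at this point, and its normalization is $\pp^1_{F_J}$.
\end{lemma}

\begin{proof}
There are $o(k)$ geometric singular points, so the $j$ conjugate points $x_i$ are smooth. The Galois stabilizer of a geometric component has index less than $j$, so it maps onto $A_J$. Thus every component contains every $x_i$, and $Y$ is geometrically irreducible. Let $Z$ be its normalization, of genus $g=o(k)$. A conic with a point of odd degree is a projective line, so it suffices to exclude $g\geq1$. If $g=1$, we regard one of the $x_i$ as the origin of $Z_\kk$.

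A nontrivial automorphism of $Z$ has at most $2g+2$ fixed points. So $A_J$ acts faithfully on the image of $X\dashrightarrow M_{g,J}$. By Theorem~\ref{thm:KZ}, this image has dimension at least $(j-3)/4$.

Let $X'$ be a smooth projective model of $X$, and let $\Sigma$ be the reduced divisor along which $Z_\kk$ has bad reduction. Let $C$ be a general very free rational curve on $X'$. Let $f\colon\mathcal S\to C$ be the relatively minimal model of the restriction of $Z_\kk$. Put $\mathcal T=T_{X'}(-\log\Sigma)$. Since $T_{X'}|_C$ is ample, every nonzero quotient bundle of $\mathcal T|_C$ has degree greater than $-\Sigma\cdot C$.

After a finite cover, $Z_\kk$ has a stable model $\pi$ in codimension one. The Kodaira--Spencer map sends the pullback of $\mathcal T$ to the logarithmic tangent bundle $(\pi_*\omega_\pi^{\otimes2})^*$ of the moduli stack. The bundle $\pi_*\omega_\pi^{\otimes2}$ is nef \cite{Kol90}. So the kernel $\mathcal F\subset\mathcal T$ satisfies $\deg(\mathcal T/\mathcal F)|_C\leq0$.

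A local section of $\mathcal F$ lifts uniquely to a vector field on the family of curves, preserving the origin if $g=1$. Near a general point of $\Sigma$, the lift is regular on the stable model over a ramified cyclic cover. Hence it is regular on the quotient of that model, and on a functorial resolution of the quotient. This resolution dominates the minimal regular model. Comparing the lift with the derivatives of the sections $x_i$, we get regular maps $\mathcal F|_C\to x_i^*\omega_f^{-1}$.

The moduli of $Z$ account for at most $3g$ dimensions. So there are $q=\lceil j/5\rceil$ letters for which the sum of these maps is generically surjective. Let $w$ be the average of $K_f\cdot x_i$ over these letters. Then $\mathcal T|_C$ has a nonzero quotient bundle of degree at most $-qw$. Therefore
\begin{equation}\label{eq:genus}
qw<\Sigma\cdot C\leq e_f,
\end{equation}
where $e_f=12\chi_f-K_f^2$ is the sum of the Euler number excesses of the singular fibers.

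If $g=1$, then $e_f=12w$. If $g\geq2$, the slope inequality $K_f^2\geq(4-4/g)\chi_f\geq0$ of \cite{Xia87} gives $e_f\leq5K_f^2$. The Hodge index theorem gives $(qK_f-(2g-2)\sum x_i)^2\leq0$. Since $x_i^2=-K_f\cdot x_i$, we get
\[
K_f^2\leq\bigl(4g-4+(2g-2)^2/q\bigr)w .
\]
In both cases $0\leq e_f\leq25gw$. This contradicts \eqref{eq:genus}, since $q>25g$.
\end{proof}

\subsection{Points on a line}\label{subsec:line}
A \emph{marking} of $J$ is a tuple of distinct points $x_i\in\pp^1(\kk)$ such that the induced map $X\dashrightarrow M_{0,J}$ is $A_J$-equivariant. A \emph{coordinate} on $J$ is an equivariant vector $x\in\kk^J$ with distinct entries. Every coordinate is a marking.

Fix a marking. For each prime divisor $v$, choose a smooth model of $\pp^1_\kk$ over $\oo_{X,v}$ on which at most $j/2$ of the points have any given reduction. Such a model is a median vertex of the tree spanned by the points, and it is unique when $j$ is odd. These models define a $\pp^1$-bundle $\pp(\mathcal E)$ in codimension one. Let $\ell_i$ be the pullback of its relative tangent bundle by $x_i$.

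Restricting to a general complete intersection curve $C$, we get a ruled surface $\mathcal S_0$ with sections $x_i$. We scale all intersection numbers and all sums over points by the factor that turns $D\cdot C$ into $\deg D$. Thus $x_i^2=\deg\ell_i$. Let $\bar x$ be the average of the classes $x_i$, and put $\beta=\beta(x)=\bar x^2$. Since $2x_i\cdot x_{i'}=x_i^2+x_{i'}^2$, the number $\beta$ is the average of the $x_i^2$. It is also the average of the $x_i\cdot x_{i'}$ with $i\neq i'$.

Let $p$ be a point of $\mathcal S_0$, possibly infinitely near. We write $i\in p$ if $x_i$ passes through $p$. Let $\theta_p\leq1/2$ be the proportion of such letters. Over a divisor $v$, the nonempty sets obtained in this way are the congruence classes of the $x_i$ modulo the successive powers of a uniformizer.

Let $\eta=\eta(x)$ be the degree of the divisor of zeros of a cross-ratio of four of the points. Then
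\begin{equation}\label{eq:crossratio}
\eta\leq2\beta,\qquad x_i\cdot x_{i'}\leq4\eta\quad(i\neq i'),\qquad|\deg\ell_i|\leq8\eta .
\end{equation}
Indeed, the first inequality is the average of $\eta\leq x_1\cdot x_2+x_3\cdot x_4$ over all quadruples. For the second, each $p$ that contains $i,i'$ and avoids two further letters contributes a zero to the corresponding cross-ratio. Two random further letters avoid $p$ with probability at least $1/4$. The third inequality follows from the second.

If $x$ is a coordinate and $j$ is odd, then $\mathcal E$ can be chosen equivariantly, and its quotients at the $x_i$ define a twist. The configuration $\langle1,x\rangle$ has defect at most $\beta$ for this twist. With Lemma~\ref{lem:height}, we get
\begin{equation}\label{eq:pencil}
\langle1,x\rangle\text{ has size at most }\beta(x),\qquad\text{and}\qquad1\preceq\beta(x).
\end{equation}

We now bound the large congruence classes. Suppose that the $x_i$ are integral at $v$ in an affine coordinate on the model. For $I'\subset J$,
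\begin{equation}\label{eq:log}
v\Bigl(\bigwedge_{i\in I'}dx_i\Bigr)\geq\sum_{p\text{ over }v}(|I'\cap p|-1)_+-1 .
\end{equation}
Here the sum is unscaled and runs over the congruence classes at $v$. To see \eqref{eq:log}, order $I'$ so that the congruence classes are intervals, and pass to consecutive differences. Then use that a wedge product of logarithmic differentials has at most a simple pole.

Let $q-3$ be the dimension of the image of $X$ in $M_{0,J}$. By Theorem~\ref{thm:KZ}, we have $q\geq j/4$. For $|I|=q$, let $\omega_I$ be the contraction of $\bigwedge_{i\in I}dx_i$ with the three vector fields of $\mathfrak{sl}_2$. This is a section of $\Omega_X^{q-3}\otimes\bigotimes_{i\in I}\ell_i$. It is nonzero, because by symmetry $X$ dominates every $M_{0,I}$. Locally it is an integral combination of wedge products with three indices omitted. So \eqref{eq:log} and $\mu_{\max}(\Omega_X^{q-3})\leq0$ give
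\begin{equation}\label{eq:omega}
v(\omega_I)\geq\sum_{p\text{ over }v}(|I\cap p|-5)_+,\qquad\qquad\avg_I\sum_vv(\omega_I)\deg v\leq q\beta .
\end{equation}
By convexity, it follows that
\begin{equation}\label{eq:clusters}
\sum_p(\theta_p-5/q)_+\leq\beta .
\end{equation}

\begin{lemma}\label{lem:surface}
Let $U$ be a configuration of size at most $\mu$. Suppose that, up to rescaling its coordinates, $U$ is obtained by evaluating at the $x_i$ a base point free linear system of degree $e$ on $\pp^1_\kk$, where $1\leq e\leq k^{0.9}$.
\begin{enumerate}
\item We have $e\beta\leq5\mu$.
\item Suppose that $U$ has untwisted size at most $\mu$, and consists of the values of a space of rational functions that contains $1$ and has polar divisor of degree $e$. Let $Q$ be a pole, regarded as a section of $\mathcal S_0$ after a finite base change. Then the scaled number of points $p$ on $Q$ with $\theta_p>0$ is $O(\mu)$.
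\end{enumerate}
\end{lemma}

\begin{proof}
After a finite base change, we divide all intersection numbers and sums by its degree. Then \eqref{eq:omega} and \eqref{eq:clusters} continue to hold.

Resolve the map $\mathcal S_0\dashrightarrow\pp(\mathcal U|_C)$ by blowing up its base points $p$, which have multiplicities $m_p\geq1$. Let $\mathsf f$ be the class of a fiber. The class $\oo(1)-\mu_{\min}(\mathcal U)\mathsf f$ pulls back to a nef class $\mathcal L=e\bar x+\alpha\mathsf f-\sum m_pE_p$, whose degree on the strict transform of each $x_i$ is at most $\mu$. Hence
\[
e^2\beta+2e\alpha-\sum m_p^2\geq0,\qquad\qquad e\beta+\alpha-\sum m_p\theta_p\leq\mu .
\]
Eliminating $\alpha$, we get
\begin{equation}\label{eq:nef}
2e\mu\geq e^2\beta+\sum_p(m_p^2-2em_p\theta_p).
\end{equation}

Call $p$ \emph{large} if $\theta_p>1/(4e)$. By \eqref{eq:clusters}, the sum of $\theta_p$ over the large points is at most $(1+o(1))\beta$. So the sum of $\theta_p^2$ over them is at most $(1/2+o(1))\beta$. In \eqref{eq:nef}, a large point contributes at least $-e^2\theta_p^2$, and any other point contributes at least $m_p^2/2$. This proves (1).

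A large point also contributes at least $m_p^2/2-2e^2\theta_p^2$. So $\sum m_p^2=O(e\mu)$, and
\[
\alpha\leq\mu+\sum m_p\theta_p\leq\mu+\frac1{4e}\sum m_p^2+e\sum_{p\text{ large}}\theta_p^2=O(\mu).
\]
In case (2), the divisor of the section $1$ of $\oo(1)$ contains the strict transform of $Q$ and misses those of the $x_i$. So every point $p$ on $Q$ with $\theta_p>0$ has been blown up. If $\pi_Q$ is their number, then $\bar x\cdot Q=\sum_{p\text{ on }Q}\theta_p\leq\pi_Q/(4e)+2\beta$. Since $\mathcal L$ is nef,
\[
\pi_Q\leq e\,\bar x\cdot Q+\alpha\leq\pi_Q/4+O(\mu).\qedhere
\]
\end{proof}

\subsection{Construction of the curve}

\begin{lemma}\label{lem:first}
On some set $J_0$ of odd size at least $k/7$, there is a coordinate $x^0$ with $\beta(x^0)\preceq1$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:height} and (HN) to Proposition~\ref{prop:lines}, and delete a letter if necessary. We get a configuration on a set $J=J_0$ of odd size at least $k/7$. It has size $\preceq\sqrt k$, and its dimension $d$ satisfies $\sqrt k/3\leq d\preceq\sqrt k$. Regard it as an $F_J$-subspace $U\subset E_J$, rescaled so that $1\in U$. Put $a=\lceil k^{0.26}\rceil$ and $a'=\lceil k^{0.3}\rceil$.

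Let $u=(u_1,u_2,u_3)$ be three combinations of a basis of $U$ with indeterminate coefficients. By Lemma~\ref{lem:growth}, we have $\dim U^a<a^3/6$. So $u$ satisfies a polynomial relation $P$ of degree at most $a$, over the field generated by $F_J$ and the indeterminates. Take $P$ of least degree. Then some partial derivative $\gamma=\partial_\nu P(u)$ is nonzero.

Differentiate $P(u)=0$ with respect to the coefficients of $u_\nu$. This shows that every element of $\gamma U$ is a polynomial of degree at most $a$ in $u$. Specialize the coefficients to general elements of $F_J$, keeping these properties. Then $u$ is a closed point of $\pp^3_{F_J}$ with residue field $E_J$.

Start with $Y=\pp^3_{F_J}$. If some form of degree at most $a'$ vanishes at $u$ and not on $Y$, replace $Y$ by a component through $u$ of its intersection with that form. We end with an integral $Y$ of degree at most $a'^3<j$, on which all such forms vanish. As in Lemma~\ref{lem:genus}, each geometric component $Y'$ contains all $j$ conjugates of $u$. In particular, $\dim Y\geq1$.

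The polynomials that represent $\gamma U$ define a map $Y'\dashrightarrow\pp^{d-1}$. It is birational onto its image because $1,u_1,u_2,u_3\in U$. The image is nondegenerate, and its Hilbert function in degree $e=\lfloor a'/a\rfloor$ is at most $\dim U^e\preceq e\sqrt k$. A nondegenerate surface or threefold in $\pp^{d-1}$ has Hilbert function at least $(d-3)e^2/2$, as one sees from its hyperplane sections. So $Y$ is a curve.

By construction, $Y$ is a component of a complete intersection of two surfaces of degree at most $a'$. Hence $h^1(\oo_Y)\leq a'^3$. By Lemma~\ref{lem:genus}, its normalization is $\pp^1_{F_J}$, and $u$ defines a coordinate $x^0$. The configuration $U$ comes from a linear system whose degree lies between $d-1$ and $aa'^2\leq k^{0.9}$. Lemma~\ref{lem:surface}(1) gives $\beta(x^0)\preceq1$.
\end{proof}

Call a configuration \emph{small} if it contains $1$, has dimension at most $k^{0.99}$, and has size at most $k^{0.6}$.

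\begin{proposition}\label{prop:curve}
There is a marking $x$ of $[k]$ with $\eta(x)\preceq1$ and the following property. Every small configuration on $[k]$ consists of the values at the $x_i$ of a space of rational functions on $\pp^1_\kk$ whose polar divisor has degree at most $k^{0.7}$.
\end{proposition}

\begin{proof}
\textit{Step 1}: We choose a maximal coordinate.

Let $J\subset J_0$ have odd size $j\geq k/10$. Let $e(j)$ be the largest $e\leq k^{0.9}$ such that $x^0|_J=\varphi(x)$ for a coordinate $x$ on $J$ and a rational function $\varphi$ of degree $e$. For such an $x$, Lemma~\ref{lem:surface}(1) applied to $\langle1,x^0\rangle$ gives $e\beta(x)\preceq1$. By \eqref{eq:pencil}, we get $e\preceq1$ and $\beta(x)\preceq1$.

Since $e(j-2)\geq e(j)$, there is a value of $j$ for which equality holds. Fix such a $J$, and a coordinate $x$ that realizes $e(j)$. Let $J'$ be $J$ or a subset of size $j-2$. Then $x$ is \emph{maximal} on $J'$: if $x|_{J'}=\varphi(x')$ for a coordinate $x'$, and $\deg\varphi\leq k^{0.8}$, then $\deg\varphi=1$.

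\smallskip
\textit{Step 2}: We show that every equivariant vector $y$ in a small configuration $U$ on $J'$ is a rational function of $x$ of degree at most $a=\lceil k^{0.62}\rceil$.

Put $a'=\lceil k^{0.01}\rceil$. By Lemma~\ref{lem:growth}, we have $\dim U^{a'}\preceq k^{0.61}$. Multiplication by $\langle1,x\rangle$ at most doubles the dimension and adds $\preceq1$ to the size. Applying the first part of Lemma~\ref{lem:growth} after each multiplication gives $\dim U^{a'}\langle1,x\rangle^a\preceq k^{0.62}$. This is less than $aa'$.

So $(x,y)$ lies on an integral curve in $\pp^1\times\pp^1$ over $F_{J'}$, of degree at most $a$ in $x$ and at most $a'$ in $y$. By Lemma~\ref{lem:genus}, there is a coordinate $x'$ with $x=\varphi(x')$ and $y=\varphi'(x')$, where $\deg\varphi\leq a'$ and $\deg\varphi'\leq a$. By maximality, $\deg\varphi=1$.

\smallskip
\textit{Step 3}: We glue the conjugates of $x$.

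For $g\in G$, the conjugate $gx$ is a coordinate on $gJ$. Suppose that $|gJ\cap g'J|\geq j-1$. On any common subset of size $j-2$, Step 2 writes $g'x$ as a function of $gx$ of degree at most $a$. By the maximality of $g'x$, this function is a M\"obius transformation.

The $j$-subsets of $[k]$ that contain a given set $I$ of at most seven letters are connected by exchanges of single letters. So all the $gx$ with $I\subset gJ$ define the same point of $M_{0,I}(\kk)$. Sending three fixed letters to $0,1,\infty$, we obtain a marking of $[k]$ that is projectively equivalent to $gx$ on each $gJ$. By \eqref{eq:crossratio} on $J$, it has $\eta\preceq1$.

Let $y$ be an equivariant vector of a small configuration on $[k]$. By Step 2, it is given on each $j$-subset by a rational function of degree at most $a$. A function of degree at most $2a$ is determined by $j-1$ values. So this function is independent of the subset and is $\kk^G$-linear in $y$. For general $y$, its polar divisor is that of the whole space.
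\end{proof}

\section{The sharp bound}\label{sec:sharp}

In this section, we contradict \eqref{eq:counter} and prove the theorems of the introduction. Let $x$ be the marking of Proposition~\ref{prop:curve}. We use the notation of Section~\ref{subsec:line} with $J=[k]$. By (M), the map $X\dashrightarrow M_{0,k}$ is generically finite, so $q=n+3$.

Let $\mathcal C\subset\bigoplus\ell_i^{-1}$ be the sheaf of covectors that annihilate $\mathfrak{sl}(\mathcal E)$ and pull back to zero on $X$. Generically, it is the conormal space of the image of $X$ in $M_{0,k}$. Its rank is $k-n-3\geq\sqrt k$. After an equivariant trivialization of the $\ell_i$, it defines a configuration on $[k]$. The Pl\"ucker coordinates of its annihilator are the $\omega_I$.

Call a small configuration on $[k]$ \emph{untwisted} if its untwisted size is at most $k^{0.6}$.

\begin{lemma}\label{lem:exists}
There is an untwisted small configuration $U_0$ with $\sqrt k/2\leq\dim U_0\preceq\sqrt k$ and untwisted size $\preceq\sqrt k$.
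\end{lemma}

\begin{proof}
By \eqref{eq:crossratio}, we have $|\deg\ell_i|\preceq1$. The sheaf $\mathfrak{sl}(\mathcal E)$ is self-dual and embeds in $\ell_1\oplus\ell_2\oplus\ell_3$, so its slopes are $\preceq1$ in absolute value. The quotient of $\bigoplus\ell_i^{-1}$ by $\mathcal C$ is an extension of subsheaves of $\mathfrak{sl}(\mathcal E)^*$ and $\Omega_X$. Hence $-\deg\mathcal C\preceq k$. By (HN), $\mathcal C$ has a subsheaf of rank at least $\sqrt k/2$ with $-\mu_{\min}\preceq\sqrt k$.

Pair this subsheaf coordinatewise with $\mathfrak{sl}(\mathcal E)\to\bigoplus\ell_i$. We get a subsheaf of $\oo_X^k$ of rank at least $\sqrt k/2$ with $\mu_{\min}\geq-\mu$, for some $\mu\preceq\sqrt k$. It lies in the configuration spanned by $1$ and the pairings of $\mathcal C$ with $\mathfrak{sl}(\mathcal E)$. By \eqref{eq:rough}, this configuration has dimension $\preceq\sqrt k$. Let $U_0$ be the part of its Harder--Narasimhan filtration with slopes at least $-\mu$.
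\end{proof}

\begin{lemma}\label{lem:onepole}
The rational functions that give an untwisted small configuration have, all together, at most one pole in $\pp^1(\overline\kk)$.
\end{lemma}

\begin{proof}
Suppose that $Q\neq Q'$ are poles, and make a finite base change over which they are defined. Let $\Pi$ be the set of points $p$ with $\theta_p>0$ that lie on $Q$ or on $Q'$. By Lemma~\ref{lem:surface}(2), their scaled number is $O(k^{0.6})$. The classes $Q-\bar x$ and $Q'-\bar x$ are multiples of the fiber class, so their product is zero. Therefore
\[
\sum_{p\in\Pi}\theta_p\geq\bar x\cdot Q+\bar x\cdot Q'-Q\cdot Q'=\beta .
\]

Let $v$ be a prime divisor after the base change, and let $\Pi_v$ be the part of $\Pi$ over a general point of $v$. Put $c_i=-|\{p\in\Pi_v:i\in p\}|$. By \eqref{eq:omega}, we have $v(\omega_I)+\sum_{i\in I}c_i\geq-5|\Pi_v|$ for all $I$. The average of the left side over $I$ is $\avg_Iv(\omega_I)-q\sum_{p\in\Pi_v}\theta_p$. Heights are unchanged by the base change, since we scale by its degree. Summing over $v$ and using \eqref{eq:omega} again, we obtain
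\[
\hgt(\mathcal C)\leq q\beta-q\beta+O(k^{0.6}).
\]
But Lemma~\ref{lem:height} gives $k\preceq\hgt(\mathcal C)$, a contradiction.
\end{proof}

The functions in $U_0$ thus have exactly one pole. By uniqueness, it is defined over $\kk$ and is compatible with the action of $G$. Move it to $\infty$, and translate so that $\sum x_i=0$. The line spanned by $x=(x_1,\dots,x_k)$ is then $G$-stable. By (M), the map $(x_1:\dots:x_k)\colon X\dashrightarrow\pp^{k-1}$ is generically finite. If $U$ is any untwisted small configuration, then Lemma~\ref{lem:onepole} applies to $U+U_0$. So \emph{$U$ consists of polynomials in $x$ of degree at most $k^{0.7}$}.

Let $D$ be the least divisor such that all $x_i$ lie in $H^0(X,D)$. Put $N=n+1$ and $c=k-N$. The first jets of the $x_i$ define a generically surjective map from $\oo_X^k$ to the rank $N$ sheaf of first jets of $\oo_X(D)$. Let $\mathcal W$ be its kernel. It has rank $c$ and contains $1$. Let $\mathcal R$ be the largest divisor along which all maximal minors of the map vanish. Define $\lambda$ by $N\lambda=N\deg D-\deg\mathcal R$. The jet sheaf has determinant $K_X+ND$, so
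\begin{equation}\label{eq:fano}
0\leq-\deg\mathcal W=\deg K_X+N\lambda<N\lambda .
\end{equation}
In particular, $\lambda>0$. The next estimate has no error term.

\begin{lemma}\label{lem:vandermonde}
Let $\mathcal U\subset\oo_X^k$ be a subsheaf of rank $d$ that consists of polynomials in $x$ of degree at most $N/4$. Then $-\deg\mathcal U\geq\lambda\binom d2$.
\end{lemma}

\begin{proof}
Filter $\mathcal U$ by the degree of polynomials. There are $d$ nonzero graded pieces, each of rank one. It suffices to show that the piece in degree $a$ has degree at most $-a\lambda$.

Fix a prime divisor $v$ with uniformizer $\pi$, and put $y_i=\pi^{v(D)}x_i$. Let $r_s$ be the number of congruence classes of the $y_i$ modulo $\pi^s$, for $s\geq1$. The $y_i$ are integral, one of them is a unit, and their sum is zero. So $r_s\geq2$. Each maximal minor is an integral combination of wedge products of $n$ of the $dy_i$. The proof of \eqref{eq:log} applies to any integral elements, and gives
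\[
v(\mathcal R)\geq\sum_{s\,:\,r_s\leq a}(N-2-r_s).
\]

Choose $a+1$ letters that represent $\min(a+1,r_s)$ classes modulo $\pi^s$ for every $s$. Each class then contains at most $1+(a+1-r_s)_+$ of them. Let $\varphi$ be a polynomial of degree at most $a$ whose values at all the $y_i$ are integral. By Lagrange interpolation at the chosen letters, its coefficient $\varphi_a$ in degree $a$ satisfies
\[
-v(\varphi_a)\leq\sum_{s\,:\,r_s\leq a}(a+1-r_s)\leq\frac aN\sum_{s\,:\,r_s\leq a}(N-2-r_s)\leq\frac aN\,v(\mathcal R).
\]
The middle inequality holds term by term, because $r_s\geq2$ and $N\geq4a$. So the coefficient of $x^a$ embeds the graded piece in $\oo_X(\lfloor-aD+\frac aN\mathcal R\rfloor)$. This sheaf has degree at most $-a\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rc}]
Lemma~\ref{lem:vandermonde} applied to $U_0$ gives $\lambda\preceq1$. Let $\mathcal W_0\subset\mathcal W$ be the part of the Harder--Narasimhan filtration with slopes at least $-c\lambda$, and let $d$ be its rank. It is $G$-stable and contains $1$. By \eqref{eq:rough}, both $d$ and $c\lambda$ are $\preceq\sqrt k$. So $\mathcal W_0$ is an untwisted small configuration, and Lemma~\ref{lem:vandermonde} applies to it. Together with \eqref{eq:fano}, this gives
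\[
N\lambda>-\deg\mathcal W\geq\lambda\binom d2+(c-d)\,c\lambda\geq\lambda\binom c2 .
\]
Hence $\binom c2<N=k-c$, that is, $\binom{c+1}2<k$. Since $c+1=k-n$, this contradicts \eqref{eq:counter}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
For $k\geq n$, the inequality $\binom{k-n}2<k$ is equivalent to $k\leq\cF(n)$. Fano varieties are rationally connected \cite{Zha06}, so Theorem~\ref{thm:rc} gives $m(n)\leq\cF(n)$ for $n\geq k_0$. Example~\ref{ex:fermat} gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klt}]
Suppose that $S_k$, with $k\geq5$, acts faithfully on an $n$-dimensional klt singularity. The proof of \cite[Theorem 2]{EJM} shows that it acts faithfully on the exceptional divisor of an equivariant plt blow-up. This divisor is rationally connected of dimension $n-1$. So $k\leq\cF(n-1)$ for $n>k_0$, by Theorem~\ref{thm:rc}. The affine cone over the $(n-1)$-dimensional variety of Example~\ref{ex:fermat} is klt and attains the bound.
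\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ed}]
By definition, $A_k$ acts faithfully on a unirational variety of dimension $\ed(A_k)$. By Theorem~\ref{thm:rc}, the integer $y=k-\ed(A_k)$ satisfies $y(y-1)\leq2k-2$. Hence $y<\sqrt{2k}+\frac12$. Essential dimension does not increase on passing to a subgroup.
\end{proof}

\section{Examples and questions}\label{sec:ex}

In this section, we recall the examples that attain the bound and state what remains open.

\begin{example}[{\cite[Example 8.1]{EJM}}]\label{ex:fermat}
Let $k=\cF(n)$. The power sums of degrees $1,2,\dots,k-n-1$ in $k$ variables cut out a smooth $n$-dimensional complete intersection in $\pp^{k-1}$. The degrees add up to $\binom{k-n}2<k$, so this variety is Fano. The permutation action of $S_k$ on it is faithful.
\end{example}

\begin{example}\label{ex:small}
The group $A_5$ acts faithfully on $\pp^1$, and $A_6$ acts faithfully on $\pp^2$. In both cases $\binom{k-n}2=6\geq k$. So Theorem~\ref{thm:rc} requires $k_0\geq7$.
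\end{example}

These actions do not extend to the symmetric groups, so they are consistent with the expectation of \cite{EJM}. Our estimates before Lemma~\ref{lem:vandermonde} are asymptotic, and they give no information in small dimensions.

\begin{question}
Can one take $k_0=7$ in Theorem~\ref{thm:rc}? In particular, is it true that $A_9$ acts faithfully on no rationally connected fourfold?
\end{question}

For large $n$, Theorem~\ref{thm:rc} shows that $A_{m(n)}$ acts faithfully on no Fano variety of dimension less than $n$. This is the hypothesis of the last theorem of \cite[Section 7]{EJM}. Hence the $n$-dimensional Fano varieties with a faithful $S_{m(n)}$-action are birationally bounded for large $n$. The stronger question of \cite{EJM} remains open.

\begin{question}
Do the $n$-dimensional Fano varieties with a faithful $S_{m(n)}$-action form a bounded family?
\end{question}

\end{document}
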